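# Dimension-free stability results for Gagliardo-Nirenberg inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the deficit in the Gagliardo-Nirenberg inequalities of Del Pino and Dolbeault controls, linearly, a trimmed relative entropy. It therefore controls the square of the $\mathrm L^1$ distance to the Barenblatt profiles. No moment or tail condition is required. The result covers the fast diffusion range, Sobolev's inequality included, and the whole porous medium range. The constant is computable and depends neither on the dimension nor on the exponent, except near one endpoint in dimensions one and two. Limit cases are the dimension-free stability of the logarithmic Sobolev inequality and a quantitative Saint-Venant inequality with optimal dependence on the dimension.

## 1. Introduction

[Del Pino and Dolbeault, 2002] found the optimal functions in the *Gagliardo-Nirenberg inequalities*
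$$\|\nabla w\|_2^\vartheta\,\|w\|_{q+1}^{1-\vartheta}\ge \mathsf C\,\|w\|_{2q}\quad(q>1),\qquad \|\nabla w\|_2^\vartheta\,\|w\|_{2q}^{1-\vartheta}\ge \mathsf C\,\|w\|_{q+1}\quad(0<q<1)$$
on $\mathbb R^d$, where $\vartheta$ is fixed by scaling and $q\le d/(d-2)$ if $d\ge3$. In terms of $v=w^{2q}$, both inequalities say that a *deficit* $\mathcal J[v]$ is nonnegative, and the optimal densities are Barenblatt profiles. Under a constraint on the second moment, [Dolbeault and Toscani, 2014] proved that $\mathcal J\ge\varphi(\mathcal F)$, where $\mathcal F$ is the relative entropy and $\varphi$ is quadratic at the origin. This controls the fourth power of an $\mathrm L^1$ distance, with a constant that degenerates as $d\to\infty$.

The function $\varphi$ cannot be improved, because $\mathcal F$ is sensitive to a small mass placed far away while $\mathcal J$ is not. We therefore allow mass to be discarded at unit cost. This defines a *trimmed relative entropy* $\mathcal F_\flat$, for which we prove
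$$\mathcal J[v]\ \ge\ c\,\inf\mathcal F_\flat\ \ge\ c'\,\inf\|v-\mathfrak B\|_1^2 .$$
The infima are taken over Barenblatt profiles. The constants are absolute if $d\ge3$ or $q\le3$, and otherwise depend only on an upper bound for $q$.

For $q>1$, quadratic estimates are known. [Carlen and Figalli, 2013] treated $d=2$, $q=3$, and [Seuffert, 2016] extended their method to other exponents. [Nguyen, 2017] controlled the gradient when $d\ge2$ and $1<q<(2d+1)/(2d-3)$. These results rest on the compactness argument of [Bianchi and Egnell, 1991], so their constants are unknown. The constructive estimates of [Bonforte et al., 2025] control a stronger distance than ours, but their constant depends on the decay of the function at infinity. Explicit constants with the right dimensional behaviour were found by [Dolbeault et al., 2025] for the Sobolev and logarithmic Sobolev inequalities, which are the two ends of the range $q>1$. See [Zhou and Zou, 2026] for the $\mathrm L^p$ Sobolev inequality.

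For $q<1$ we know of no earlier quadratic estimate. The optimal functions then have a free boundary, and the limit $q\to0$ is the *Saint-Venant inequality*. Its sharp stability is due to [Brasco et al., 2015], and [Guerra et al., 2026] recently obtained a computable dimensional constant for the closely related Faber-Krahn inequality.

Let us outline the strategy. For $q>1$ we follow the scheme of [Dolbeault et al., 2025]: cut the perturbation according to its size, then reach the local regime by a flow. The spectral information comes from [Denzler and McCann, 2005]. The new difficulty is that the inequality involves three norms, and that the cost of a dilation vanishes at the critical exponent. This cost has to be cancelled exactly.

For $q<1$ we do not linearize. We start from the transport proof of [Cordero-Erausquin et al., 2004] and combine its remainder with a Cheeger inequality, in the spirit of [Figalli et al., 2010], [Fathi et al., 2016] and [Cordero-Erausquin, 2017]. As in the five gradients inequality of [De Philippis et al., 2016], we test against a nonlinear function of the displacement. The main point is that a suitable bounded test field gives a closed, dimension-free estimate at every large truncation scale. A continuity argument in that scale then makes the estimate global.

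Section 2 introduces the functionals. The two main results, Theorems 2 and 5, are proved in Section 3. Consequences and optimality are discussed in Section 4.

## 2. The deficit and the trimmed relative entropy

Let $p>1/2$, $p\ge1-1/d$, $p\ne1$, and $q=1/(2p-1)$. Define
$$\tau(x):=1+\frac{p-1}{2p}\,(d-|x|^2),\qquad \mathfrak B:=(\tau_+/\nu)^{\frac1{p-1}},\qquad g:=\mathfrak B^{p-\frac12},$$
where $\nu>0$ is such that $\int\mathfrak B\,dx=1$. Then
$$\nabla(\tau\mathfrak B)=-x\,\mathfrak B,\qquad\int\tau\,\mathfrak B\,dx=1,\qquad\int|x|^2\,\mathfrak B\,dx=d.$$
With $U(s):=\nu s^p/(p-1)$ and $\kappa:=\frac p{p-1}+\frac d2$, we have $U'(\mathfrak B)=\kappa-|x|^2/2$ wherever $\mathfrak B>0$. The *relative entropy* of a function $u\ge0$ is
$$\mathcal F[u]:=\int\mathsf f(x,u)\,dx,\qquad \mathsf f(x,s):=U(s)-U(\mathfrak B)+\big(\tfrac12|x|^2-\kappa\big)(s-\mathfrak B)\ge0 .$$

A probability density $v$ is *admissible* if $w:=v^{p-1/2}$ satisfies $\nabla w\in\mathrm L^2$ and, unless $p=1-1/d$, also $w\in\mathrm L^{q+1}$. By truncation and mollification, it can be approximated by densities with $w\in C_c^\infty$, with convergence of $v$ in $\mathrm L^1$ and of $w$ in these norms. Set
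$$\mathsf K[w]:=\frac{\|\nabla w\|_2^2}{\|\nabla g\|_2^2},\qquad\mathsf P[w]:=\frac{\|w\|_{q+1}^{q+1}}{\|g\|_{q+1}^{q+1}},\qquad \mathcal J[v]:=\frac d2\,(\mathsf K-1)-\Big(d+\frac1{p-1}\Big)(\mathsf P-1).$$
If the second moment is finite, an integration by parts gives $\mathcal J=\frac12\mathcal I-\mathcal F$, where $\mathcal I[v]:=\int v\,|\nabla U'(v)+x|^2dx$. Up to normalization, $\mathcal J$ is therefore the deficit of [Dolbeault and Toscani, 2014]. We write $v_{a,\sigma}(x):=\sigma^dv(a+\sigma x)$ and $w_{a,\sigma}:=v_{a,\sigma}^{p-1/2}$.

The *trimmed relative entropy* is
$$\mathcal F_\flat[v]:=\inf_{0\le u\le v}\Big\{\mathcal F[u]+\int(v-u)\,dx\Big\}.$$
The minimization is pointwise: it caps the slope $\partial_s\mathsf f$ at $1$. Hence Fatou's lemma applies to $\mathcal F_\flat$. The choices $u=v$ and $u=0$ give $\mathcal F_\flat\le\min\{\mathcal F,2\}$. Trimming does not destroy the Csiszár-Kullback inequality.

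**Lemma 1.** *Let $L=1$ if $p>1$ and $L=1+1/|\kappa|$ if $p<1$. Every probability density satisfies $\mathcal F_\flat[v]\ge\frac1{8L}\|v-\mathfrak B\|_1^2$.*

*Proof.* Let $\mathfrak B^s\le\mathfrak B$ be the profile defined by $U'(\mathfrak B^s)=\kappa-s-|x|^2/2$, extended by $0$. Its mass is $(1-s/\kappa)_+^{\kappa-1}\ge1-Ls$. Where $u\le v\le\mathfrak B$, we have $\mathsf f(x,u)\ge\mathsf f(x,v)=\int_0^\infty(\mathfrak B^s-v)_+\,ds$. With $M:=\int(\mathfrak B-v)_+dx=\frac12\|v-\mathfrak B\|_1$, we get $\mathcal F_\flat[v]\ge\int_0^\infty(M-Ls)_+\,ds=M^2/(2L)$. ∎

## 3. Stability results for Gagliardo-Nirenberg inequalities

### 3.1. A first case: $q>1$

**Theorem 2.** *Let $p_0\in(1/2,1)$. There is a computable $c>0$, depending only on $p_0$, such that for all $d\ge1$, all $p<1$ with $p\ge\max\{p_0,1-1/d\}$, and all admissible $v$,*
$$\mathcal J[v]\ge c\inf_{a\in\mathbb R^d,\ \sigma>0}\left(\mathcal F_\flat[v_{a,\sigma}]+\frac{\|\nabla w_{a,\sigma}-\nabla g\|_2^2}{\|\nabla w_{a,\sigma}\|_2^2}\right).$$

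For $d\ge3$, the choice $p_0=2/3$ covers the whole range. In this subsection, $c$, $C$ and the constants in $O(\cdot)$ depend only on $p_0$. Let
$$N:=\frac1{1-p},\qquad n:=2N-d,\qquad\theta:=\frac dn,\qquad\gamma:=1-\frac2n .$$
Then $2+c\le N\le n<2N$ and $q=N/(N-2)\le C$. By the arithmetic-geometric mean inequality,
$$\mathcal J=\frac n2\big(\theta\,\mathsf K+(1-\theta)\,\mathsf P-1\big)\ \ge\ \mathcal J_*:=\frac n2\big(\mathsf K^\theta\,\mathsf P^{1-\theta}-1\big),$$
and $\mathcal J_*$ is invariant under $v\mapsto v_{a,\sigma}$. If $N=d$, then $\theta=1$ and $\mathsf P$ is to be ignored. For functions of arbitrary mass, the Gagliardo-Nirenberg inequality reads
$$\mathsf K[w]^\theta\,\mathsf P[w]^{1-\theta}\ge\Big(\int|w|^{2q}dx\Big)^\gamma.\tag{1}$$

For the local analysis we change the unit of length, so that $d\mu:=\mathfrak B\,dx$ is proportional to $\rho^{-N}dx$ with $\rho:=1+|x|^2$. Its moments are
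$$\int\rho^k\,d\mu=\frac{\Gamma(N)\,\Gamma(n/2-k)}{\Gamma(N-k)\,\Gamma(n/2)},\qquad k<\frac n2.\tag{2}$$
We shall use
$$\bar\rho:=\int\rho\,d\mu=\frac{2N-2}{n-2},\qquad\hat\rho:=\frac{2N}n,\qquad \mathsf s^2:=\int\frac{(\rho-\hat\rho)^2}\rho\,d\mu=\frac{2d}{n(n-2)},\qquad \mathsf E:=\frac{n\,(N-2)^2}{n-2}.$$
Notice that $\int\rho^{-1}d\mu=1/\hat\rho$, $\tau=\rho/\bar\rho$, $\bar\rho\le C$, $cN^2\le\mathsf E\le CN^2$ and $c/N\le\mathsf s\le C\theta$.

Let $\mathcal D(u):=\int\rho^2|\nabla u|^2d\mu$. Since $-\Delta g=(N-2)\big(N\rho^{-2}-(N-d)\rho^{-1}\big)g$, we have
$$\theta\,\mathsf E\,\mathsf K[gu]=\mathcal D(u)+(N-2)\int\big(N-(N-d)\rho\big)u^2\,d\mu,\qquad\mathsf P[gu]=\frac1{\bar\rho}\int\rho\,|u|^{q+1}d\mu.\tag{3}$$
Let $|\cdot|_2$ be the norm of $\mathrm L^2(\mu)$, and let $\Pi$ be the orthogonal projection in that space onto $\mathcal Z:=\operatorname{span}\{1,1/\rho,x_i/\rho\}$. Finally set
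$$\|r\|^2:=\int\rho\,r^2d\mu,\qquad\ell(r):=\int(\rho-\hat\rho)\,r\,d\mu,$$
so that $|r|_2\le\|r\|$ and $\int|\rho-\hat\rho|\,|r|\,d\mu\le\mathsf s\,\|r\|$.

**Lemma 3.** *If $r$ is bounded and $\mathcal D(r)<\infty$, then*
$$\mathcal D(r)+2(N-d)\|r\|^2-4N|r|_2^2\ \ge\ 2(N-d)\frac{\ell(r)^2}{\mathsf s^2}+cN\|r\|^2-CN|\Pi r|_2^2 .$$

*Proof.* With $f=\rho r$, the left-hand side equals $\int|\nabla f|^2d\mu-2N\int f^2\rho^{-1}d\mu$. The spectrum of the form $\int|\nabla f|^2d\mu$ on $\mathrm L^2(\mu/\rho)$ is known: see [Denzler and McCann, 2005] and [Bonforte et al., 2010]. It consists of $[(n/2+1)^2,\infty)$ and of the eigenvalues
$$2Nj-4k\,(j-k+d/2-1),\qquad j=l+2k<n/2+1,\quad k\ge0,$$
where $l$ is the degree of the spherical harmonic.

For $j\le2$ we find $0$, $2N$ and $2n$, with eigenfunctions $1$, $x_i$ and $\rho-\hat\rho$, and also $4N$ if $d\ge2$. If $j\ge3$, then $n>4$ and the eigenvalue is at least $j(n+2-j)\ge3(n-1)\ge9N/4$. Moreover $(n/2+1)^2-2N\ge(N-2)^2/4$.

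Write $r=\zeta+r_\perp$, where $\zeta$ is the projection of $r$ on $\mathcal Z$ for the norm $\|\cdot\|$. The left-hand side is then at least
$$-2N\hat\rho\,\Big(\int r\,d\mu\Big)^2+2(N-d)\frac{\ell(r)^2}{\mathsf s^2}+cN\|r_\perp\|^2,$$
and $|\int r\,d\mu|\le|\Pi r|_2$. By (2), the ratio $\|\cdot\|^2/|\cdot|_2^2$ equals $\bar\rho$, $\frac{2N+2}{n-2}$ and $\frac{2N+2}n$ on the $\mathrm L^2(\mu)$-orthogonal functions $1$, $\frac1\rho-\frac1{\hat\rho}$ and $\frac{x_i}\rho$. By parity, the two norms are therefore uniformly equivalent on $\mathcal Z$. Since $\zeta=\Pi r-\Pi r_\perp$, we get $\|r\|\le C(\|r_\perp\|+|\Pi r|_2)$, and the result follows. ∎

Let $H[v]:=\inf_{a,\sigma}\|\sqrt{v_{a,\sigma}}-\sqrt{\mathfrak B}\|_2$. The infimum is attained if $H<\sqrt2$, because the overlap of the two functions tends to $0$ as $(a,\log\sigma)\to\infty$.

**Proposition 4.** *There is $H_0\in(0,1)$, depending only on $p_0$, such that if $v$ is admissible, $H=H[v]\le H_0$, and the infimum is attained at $(a,\sigma)=(0,1)$, then*
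$$\mathcal J_*[v]\ge c\,\Big(H^2+\mathcal F_\flat[v]+\frac{\mathsf K[w-g]}{\mathsf K[w]}\Big).$$

*Proof.* We use a small parameter $\eta\in(0,1/2]$, and $C_\eta$ denotes constants that may depend on it. We choose $\eta$ first and $H_0\le\eta$ afterwards. Write $w=gu$ and
$$r:=\max\{-\eta,\min\{u-1,\eta\}\},\qquad z:=|u-1-r|,\qquad\varepsilon:=\int z^{2q}d\mu,\qquad\mathsf a:=u^2-z^2-1 .$$
Then $\mathcal D(u)=\mathcal D(r)+\mathcal D(z)$ and $\|r\|\le C\eta$. Since $z^q\le|u^q-1|$, we also have $\varepsilon\le H^2$. We shall repeatedly use that $|r|=\eta$ wherever $z>0$.

*Step 1: orthogonality.* By minimality, $u^q-1$ is orthogonal in $\mathrm L^2(\mu)$ to $x_i/\rho$ and to $1/\rho-1/\hat\rho$. Its mean is $-H^2/2$, so $|\Pi(u^q-1)|_2=H^2/2\le\eta H$. From the pointwise bound $|u^q-1-qr|\le C\eta|r|+C_\eta z^q$ we deduce
$$H^2\le C\|r\|^2+C_\eta\varepsilon,\qquad|\Pi r|_2^2\le C\eta^2\|r\|^2+C_\eta\varepsilon.\tag{4}$$
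For small $\eta$, Lemma 3 then gives $(1-\eta)\,\mathcal D(r)\ge\Lambda$, where
$$\Lambda:=4N|r|_2^2-2(N-d)\|r\|^2+2(N-d)\frac{\ell(r)^2}{\mathsf s^2}+c_1N\|r\|^2-C_\eta N\varepsilon$$
and $c_1>0$ does not depend on $\eta$.

*Step 2: pointwise estimates.* Let
$$V(t):=(N-2)\Big[\frac{2(t^{q+1}-1)}{q+1}-t^2+1\Big],\qquad W(t):=(N-2)\Big[\frac{t^{2q}-1}q-t^2+1\Big].$$
Since $(N-2)(q-1)=2$, Taylor's formula gives $V(1+r)=(2+O(\eta))r^2$ and $W(1+r)=(4+O(\eta))r^2$. We claim that
$$V(u)-V(z)+V(0)\ge V(1+r),\tag{5}$$
and that $\widetilde W:=W(u)-W(z)+W(0)$ satisfies
$$|\widetilde W-4r^2|\le C\eta\,r^2+C_\eta z^{2q}.\tag{6}$$
For $u\le1+\eta$, (5) holds because $V$ decreases on $[0,1]$. For $u=b+z$ with $b=1+\eta$, it holds because
$$V'(b+t)-V'(t)=2(N-2)\big[(b+t)^q-t^q-b\big]\ge0 .$$
To prove (6), note that $|W''(t)|\le C(1+t)^{2q-2}(1+|\log t|)$. Hence $|W'|\le C$ on $[0,1]$ and $|W'(b+t)-W'(t)|\le C(1+t)^{2q-1}$. Where $z>0$, this gives
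$$|\widetilde W-W(1+r)|\le Cz(1+z)^{2q-1}\le\eta^3+C_\eta z^{2q}.$$

Next, there is $\gamma'\in[\gamma+c/N,1]$ such that the norm of $\rho-\hat\rho$ in $\mathrm L^{2/(2-\gamma')}(\mu)$ is at most $C\mathsf s$. If $n\ge6$, take $\gamma'=1$, since (2) gives $\int(\rho-\hat\rho)^2d\mu=\frac n{n-4}\bar\rho\,\mathsf s^2+\mathsf s^4$. If $n<6$, use (2) together with $\mathsf s\ge c$ and $\frac2{2-\gamma}=\frac{2n}{n+2}\le\frac n2-c$.

Set $\varepsilon':=\varepsilon^{\gamma'}\ge\varepsilon$. Since $q\gamma'\ge q\gamma\ge1$, we have $|\mathsf a-2r|\le r^2+3z\le C\eta|r|+C_\eta z^{q\gamma'}$. Hölder's inequality yields
$$\ell(\mathsf a)=2\,\ell(r)+\mathsf s\;O\big(\eta\|r\|+C_\eta\sqrt{\varepsilon'}\big).\tag{7}$$

*Step 3: the bounded part.* Define $\alpha$ and $\beta$ by
$$\theta\,\mathsf E\,\alpha:=\Lambda+(N-2)\int\big(N-(N-d)\rho\big)\,\mathsf a\,d\mu,\qquad\beta:=\frac{n-2}{2(N-2)}\int\rho\,\Big(\mathsf a+\frac{V(1+r)}{N-2}\Big)d\mu .$$
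By (3) and (5),
$$\mathsf K[w]\ge1+\alpha+\mathsf K[gz]+\frac{\eta\,\mathcal D(r)}{\theta\,\mathsf E},\qquad\mathsf P[w]\ge1+\beta+\mathsf P[gz].\tag{8}$$
The constraint $\int u^{2q}d\mu=1$ can be written as $\int\mathsf a\,d\mu=-\varepsilon/q-\frac1{N-2}\int\widetilde W\,d\mu$. With $\Xi:=\theta\alpha+(1-\theta)\beta+\gamma\varepsilon$, it gives the two identities
$$\mathsf E\,\Xi=\Lambda+\int\big[(N-d)\,\rho\,V(1+r)-N\widetilde W\big]d\mu,$$
$$\beta+\gamma\varepsilon=\frac{n-2}{2(N-2)}\Big[\ell(\mathsf a)+\frac1{N-2}\int\big(\rho\,V(1+r)-\hat\rho\,\widetilde W\big)d\mu\Big].$$
By (6), the first one becomes
$$\mathsf E\,\Xi=2(N-d)\frac{\ell(r)^2}{\mathsf s^2}+c_1N\|r\|^2+N\,O\big(\eta\|r\|^2+C_\eta\varepsilon\big).\tag{9}$$
Using (6), (7), (9) and $1/N\le C\mathsf s$, we find that $\beta+\gamma\varepsilon$ and $\theta(\beta-\alpha)=\beta+\gamma\varepsilon-\Xi$ are both of the form
$$\frac{n-2}{N-2}\,\ell(r)+\mathsf s\;O\big(\eta\|r\|+C_\eta\sqrt{\varepsilon'}\big).\tag{10}$$
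Since $\mathsf s\le C\theta$, we get $|\alpha|+|\beta|\le C\eta$ if $H_0$ is small enough. By Taylor's formula,
$$(1+\alpha)^\theta(1+\beta)^{1-\theta}\ge1-\gamma\varepsilon+\Xi-(1+C\eta)\,\frac{1-\theta}{2\theta}\,\big(\theta(\beta-\alpha)\big)^2 .$$
Now observe that
$$\mathsf E\;\frac{1-\theta}{2\theta}\,\Big(\frac{n-2}{N-2}\Big)^2=\frac{2(N-d)}{\mathsf s^2}.$$
So the terms in $\ell(r)^2$ coming from (9) and (10) cancel, and the remaining errors are $N\,O(\eta\|r\|^2+C_\eta\varepsilon')/\mathsf E$. We now fix $\eta$ small, and obtain
$$(1+\alpha)^\theta(1+\beta)^{1-\theta}\ge1-\gamma\varepsilon+\frac{c\,\|r\|^2-C\varepsilon'}N.\tag{11}$$

*Step 4: the excess.* Let $\widetilde{\mathsf K}:=1+\alpha+(1-\frac1{2d})\mathsf K[gz]$, and note that $(1-\frac1{2d})^\theta\ge1-\frac1n\ge\gamma$. We use (8), the superadditivity of the geometric mean, (11), and (1) applied to $gz$:
$$\widetilde{\mathsf K}^\theta\,\mathsf P[w]^{1-\theta}\ge1+\gamma\,(\varepsilon^\gamma-\varepsilon)+\frac{c\,\|r\|^2-C\varepsilon'}N .$$
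We have $\varepsilon^\gamma-\varepsilon\ge(\gamma'-\gamma)\,\varepsilon'\log(1/\varepsilon)$ and $\varepsilon\le H_0^2$. For $H_0$ small, the right-hand side is therefore at least $1+c\,(\|r\|^2+\varepsilon)/N$. With $\mathsf K=\mathsf K[w]$, we also have $(\mathsf K/\widetilde{\mathsf K})^\theta\ge1+\theta(\mathsf K-\widetilde{\mathsf K})/\mathsf K$. By (8), we conclude that
$$\mathcal J_*[v]\ge c\,\Big(\|r\|^2+\varepsilon+\frac{\mathsf K[gz]+\mathcal D(r)/(\theta\,\mathsf E)}{\mathsf K[w]}\Big).$$

This controls $H^2$ by (4). It also controls the gradient term, because $\mathsf K[w]\ge1/2$, $\mathsf K[w-g]\le2\mathsf K[gr]+2\mathsf K[gz]$, and $\mathsf K[gr]\le\mathcal D(r)/(\theta\mathsf E)+C|r|_2^2$ by (3).

Finally, test $\mathcal F_\flat$ with $\min\{v,(1+\eta)^{2q}\mathfrak B\}$. Since
$$\mathsf f(x,t\mathfrak B)=\tau\mathfrak B\,\frac{t^p-1-p(t-1)}{p-1}\le\tau\mathfrak B\,(t-1)^2,$$
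we get $\mathcal F_\flat[v]\le C(\|r\|^2+\varepsilon)$. ∎

*Proof of Theorem 2.* If $H[v]\le H_0$, apply Proposition 4. Assume that $H[v]>H_0$. We can choose $\sigma$ with $\mathsf K[w_{0,\sigma}]\ge1$, by scaling if $N>d$ and by Sobolev's inequality if $N=d$. The infimum in the theorem is therefore at most $6$, and it suffices to prove that $\mathcal J[v]\ge c$. By density we may assume that $w\in C_c^\infty$.

In the units of Section 2, solve the fast diffusion equation
$$\partial_tv=\nabla\cdot\big(v\,(\nabla U'(v)+x)\big)$$
with initial datum $v$. For $p\ge1-1/d$, the solution is continuous in $\mathrm L^1$, converges to $\mathfrak B$, and satisfies $\frac d{dt}\mathcal F=-\mathcal I$ and $\frac d{dt}\mathcal I\le-2\,\mathcal I$. See [Otto, 2001], [Carrillo and Vázquez, 2003] and [Bonforte et al., 2025]. Thus $\mathcal J$ is nonincreasing, and $H[v(t)]=H_0$ at some time $t$. Proposition 4 gives $\mathcal J[v]\ge\mathcal J[v(t)]\ge cH_0^2$. ∎

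### 3.2. A second case: $q<1$

**Theorem 5.** *There is a computable absolute constant $c>0$ such that, for all $d\ge1$, all $p>1$ and all admissible $v$,*
$$\mathcal J[v]\ge c\inf_{a\in\mathbb R^d}\Big(\mathcal F_\flat[v_{a,1}]+\int v_{a,1}\,\min\big\{1,|\nabla U'(v_{a,1})+x|^2\big\}\,dx\Big).$$

In this subsection all constants are absolute. Given a centred ball $\Omega'\subset\{\tau>0\}$, we write $\mathbb E[f]:=\int_{\Omega'}f\,\mathfrak B\,dy$. Let $\mathsf m$ be the probability measure proportional to $\tau\mathfrak B\,\mathbf 1_{\Omega'}\,dy$.

**Lemma 6.** *If $f\ge0$ is Lipschitz and $\mathsf m(f=0)\ge1/2$, then $\mathbb E[(1+\tau)f]\le C\,\mathbb E[\tau\,|\nabla f|]$.*

*Proof.* The measure $\mathsf m$ is radial and log-concave. Its second moment is at most $d$, because $(|y|^2-d)(\tau-1)\le0$. Such measures have a spectral gap bounded below by an absolute constant [Bobkov, 1999, 2003]. For log-concave measures, this implies Cheeger's inequality with an absolute constant [Ledoux, 2004], [Milman, 2009]. Hence $\mathbb E[\tau f]\le C\,\mathbb E[\tau|\nabla f|]$.

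Let $F:=y/\sqrt{d+|y|^2}$. We integrate by parts, and the boundary term has a favourable sign:
$$\mathbb E[f\,y\cdot F]\le\mathbb E[\tau\operatorname{div}(fF)]\le\sqrt d\;\mathbb E[\tau f]+\mathbb E[\tau|\nabla f|].$$
Where $\tau\le1$ we have $y\cdot F\ge\sqrt{d/2}$, which concludes the proof. ∎

For a positive definite symmetric matrix $A$, define
$$G(A):=\operatorname{tr}A-d+\frac{(\det A)^{1-p}-1}{p-1}.$$
Let $\Phi(s):=s-1-\log s$. Since $p>1$, we have $G(A)\ge\sum_i\Phi(s_i)$, where the $s_i$ are the eigenvalues of $A$. From $|s-1|\le\Phi(s)+\sqrt{2\Phi(s)}$ we deduce, for the Hilbert-Schmidt norm,
$$|A-\mathrm{Id}|\le G(A)+\sqrt{2\,G(A)}.\tag{12}$$

*Proof of Theorem 5.* The infimum is at most $3$, so we may assume that $\mathcal J[v]$ is small. It is enough to consider $w\in C_c^\infty$. Indeed, along an approximating sequence, Lemma 1 keeps the translations bounded and Fatou's lemma applies. Fix $\delta>\mathcal J[v]$.

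*Step 1: transport.* Let $\Omega$ be an open ball containing the support of $w$. Set $\Omega':=\{\tau>1/k\}$ and $v_k:=c_k(w+1/k)^{2q}\mathbf 1_\Omega$, where $c_k\to1$ is such that $\int v_k\,dx=\int_{\Omega'}\mathfrak B\,dy$. The Brenier map $y\mapsto x$ from $\mathfrak B\mathbf 1_{\Omega'}$ to $v_k$ is a smooth diffeomorphism between the closed balls, by [Caffarelli, 1996] and [Urbas, 1997]. We regard every quantity as a function of either $x$ or $y$, and set
$$h:=x-y,\quad A:=D_yx,\quad e:=\nabla U'(v_k)(x)+y,\quad\tau:=\tau(y),\quad\tau':=\nu\,v_k(x)^{p-1}=\tau\,(\det A)^{1-p}.$$
We also write $G:=G(A)$ and $G':=G(A^{-1})$. Then $D_yh=A-\mathrm{Id}$ and $D_xh=\mathrm{Id}-A^{-1}$. For a Lipschitz field $\psi$,
$$\mathbb E[y\cdot\psi]=\mathbb E[\tau\operatorname{div}_y\psi]+o(1),\qquad\mathbb E[(y-e)\cdot\psi]=\mathbb E[\tau'\operatorname{div}_x\psi]+o(1).\tag{13}$$
The errors are boundary terms. They vanish as $k\to\infty$, uniformly over bounded fields, because the pressures $\tau\mathfrak B$ and $\nu v_k^p$ tend to $0$ on the respective boundaries. All fields used below are bounded independently of $k$ and of the parameter $R$. We take $k$ large and absorb the errors into $\delta$.

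Expanding $|e|^2$ and using the second identity with $\psi=y$, we get
$$\tfrac12\,\mathbb E[|e|^2]+\mathbb E[\tau'G']=\mathcal J[v]+o(1)\le\delta.\tag{14}$$

Fix a smooth nonincreasing function $\chi_1$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Let $\mathcal H(t):=\int_0^ts\,\chi_1(s)\,ds$ and, for $R\ge1$,
$$D_R:=\min_{a\in\mathbb R^d}\int\mathcal H\big(|h-a|/R\big)\,d\mathsf m .$$
A minimizer exists in the convex hull of the range of $h$. Translating $v_k$ replaces $h$ by $h-a$ and does not change $A$, $e$ or $\tau'$. For a given $R$ we may thus assume that $a=0$ is a minimizer. With $\chi_0:=\chi_1(|h|/R)$, this implies $\int\chi_0\,h\,d\mathsf m=0$. Define
$$X:=\mathbb E[\tau\,G\,\mathbf 1_{|h|\le R}],\qquad Y:=\mathbb E[(1+\tau)\mathbf 1_{|h|>R/2}],\qquad Z:=\mathbb E\big[(1+\tau)\min\{|h|,R\}^2\big].$$

*Step 2: if $D_R\le1/64$, then*
$$Y\le CX/R\qquad\text{and}\qquad Z\le CRX.\tag{15}$$
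Since $\mathcal H(1/4)=1/32$, we have $\mathsf m(|h|\le R/4)\ge1/2$. Let $\zeta=\zeta(|h|)$ be equal to $0$ for $|h|\le R/4$, to $1$ for $|h|\ge R/2$, and affine in between. Lemma 6 applied to $\zeta^2$, together with (12), gives
$$\mathbb E[(1+\tau)\zeta^2]\le\frac CR\Big(X+\sqrt{X\,\mathbb E[\tau\zeta^2]}\Big).$$
This proves the first bound.

Next let $\phi:=\chi_0h$, and let $m\in\mathbb R^d$ be the vector of the $\mathsf m$-medians of its coordinates. Then $|m|^2\le2\int|\phi|^2d\mathsf m\le2R^2$. Apply Lemma 6 to each $(\phi_i-m_i)_\pm^2$ and sum. By the Cauchy-Schwarz inequality and (12), the quantity $Z_0:=\mathbb E[(1+\tau)|\phi-m|^2]$ satisfies
$$Z_0\le C\,\mathbb E\big[\tau\,|\phi-m|\,|D_y\phi|\big]\le C\big(RX+\sqrt{Z_0X}\big).$$
Hence $Z_0\le CRX$. Since $\phi$ has mean zero, $|m|^2\le CZ_0$. Therefore $Z\le CZ_0+R^2Y\le CRX$.

*Step 3: a bounded test field.* Let $t:=\min\{1,R/|h|\}$ and
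$$\chi:=2t-t^2,\qquad b:=-|h|\,\frac{d\chi}{d|h|}=2t(1-t),\qquad\psi:=\chi\,h,\qquad\omega:=h/|h| .$$
Then $\chi-b=t^2$ and $|\psi|\le2\min\{|h|,R\}$. Observe that
$$\tau\,(\operatorname{tr}A-d)+\tau'(\operatorname{tr}A^{-1}-d)=\tau G+\tau'G' .$$
Subtracting the two identities in (13), we find
$$\mathbb E[e\cdot\psi]=\mathbb E\big[\tau\big(\chi G-b\,(\omega\cdot A\omega-1)\big)\big]+\mathbb E\big[\tau'\big(\chi G'-b\,(\omega\cdot A^{-1}\omega-1)\big)\big]+o(1).$$
The factor of $\tau$ equals $G$ where $|h|\le R$. Elsewhere, by (12), it is at least $t^2G-b\sqrt{2G}\ge-b^2/(2t^2)\ge-2$. The factor of $\tau'$ is at least $-b\sqrt{2G'}\ge-G'-b^2/2$. With $S:=\mathbb E[\tau'b^2]$, it follows from (14) that
$$X\le C\big(\sqrt{\delta Z}+Y+\delta+S\big).\tag{16}$$

We claim that $S\le C(Y+\delta)$.

If $p\le2$, we use $\operatorname{tr}A^{-1}-d\ge-\log\det A$, which gives $G'\ge\Phi(\tau/\tau')/(p-1)\ge\Phi(\tau/\tau')$. Thus $G'\ge1$ wherever $\tau'\ge8\tau$. Hence $\tau'\le8\tau+\tau'G'$, and the claim follows.

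If $p\ge2$, then $|y|^2\le d+4\le5d$. Where $\tau'>\tau$ we have $\det A<1$, so that $\operatorname{tr}A^{-1}\ge d$. Hence $S\le Y+\frac1d\mathbb E[\tau'b^2\operatorname{tr}A^{-1}]$. The second identity in (13), applied to the field $b^2y$, gives
$$\mathbb E[\tau'b^2\operatorname{tr}A^{-1}]=\mathbb E[b^2\,(y-e)\cdot y]-\mathbb E[\tau'\,y\cdot\nabla_x(b^2)]+o(1).$$
Since $|\nabla_xb|\le\frac2R|A^{-1}-\mathrm{Id}|$, we deduce from (12) and (14) that
$$S\le C\big(Y+\sqrt{\delta Y}+\delta+\sqrt{\delta S}\big).$$
This proves the claim.

*Step 4: continuity in $R$.* If $D_R\le1/64$, then (15) and (16) give
$$X\le C\big(\sqrt{\delta RX}+X/R+\delta\big).$$
So there is an absolute constant $R_0$ such that, for every $R\ge R_0$,
$$D_R\le\tfrac1{64}\quad\Longrightarrow\quad X\le CR\,\delta\quad\text{and}\quad D_R\le CZ/R^2\le C_1\delta .$$
Here $C_1$ does not depend on $R$. We may assume that $C_1\delta<1/64$. The function $R\mapsto D_R$ is continuous and tends to $0$ at infinity, and it cannot take the value $1/64$ on $[R_0,\infty)$. Hence $D_{R_0}<1/64$. From now on $R=R_0$, and
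$$X+Y+Z\le C\delta .$$

*Step 5: conclusion.* Since $\nabla U'(v_k)+x=e+h$, the second term in the theorem, evaluated at $v_k$, is at most $2\,\mathbb E[|e|^2]+2Z\le C\delta$.

To bound $\mathcal F_\flat[v_k]$, take $u:=\chi_0v_k$. Then $\int(v_k-u)\,dx\le Y$. We use $U(u)\le\chi_0U(v_k)$, $\kappa=\frac p{p-1}\tau+\frac12|y|^2$ and $\int\mathsf f(x,0)\,dx=\mathbb E[\tau]+o(1)$ to get
$$\mathcal F[u]\le\mathbb E\Big[\chi_0\Big(\frac{\tau'-\tau}{p-1}+y\cdot h+\frac{|h|^2}2\Big)\Big]+\mathbb E[(1-\chi_0)\,\tau]+o(1).$$
Let $b_0:=-|h|\,d\chi_0/d|h|$, so that $0\le b_0\le C\,\mathbf 1_{|h|>R/2}$. By (13),
$$\mathbb E\Big[\chi_0\Big(\frac{\tau'-\tau}{p-1}+y\cdot h\Big)\Big]=\mathbb E[\tau\chi_0G]+\mathbb E[\tau\,b_0\,(1-\omega\cdot A\omega)]+o(1)\le X+CY+o(1).$$
Hence $\mathcal F_\flat[v_k]\le C\delta$. The translations remain bounded as $k\to\infty$. We pass to the limit by Fatou's lemma, and then let $\delta\to\mathcal J[v]$. ∎

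## 4. Some consequences

### 4.1. Scale invariant and entropy – entropy production forms

In this subsection $p\ge p_0$, and $c$ depends only on $p_0$. Let
$$\lambda:=2+\frac2{d\,(p-1)},\qquad\mathsf Q[v]:=\mathsf K[w]\,\mathsf P[w]^{-\lambda},\qquad\Delta[v]:=\inf_{a,\sigma}\mathcal F_\flat[v_{a,\sigma}].$$
The quotient $\mathsf Q$ is invariant under $v\mapsto v_{a,\sigma}$. The Gagliardo-Nirenberg inequalities amount to $\mathsf Q\ge1$.

**Corollary 7.** *Every admissible $v$ satisfies*
$$\mathsf Q[v]-1\ \ge\ \frac cd\,\Delta[v]\ \ge\ \frac c{8Ld}\,\inf_{a,\sigma}\|v_{a,\sigma}-\mathfrak B\|_1^2 ,$$
*and $L$ is bounded in terms of $p_0$ only.*

*Proof.* Choose the scale so that $\mathsf P=1$, which is unnecessary if $p=1-1/d$. Then $\mathcal J=\frac d2(\mathsf Q-1)$, and Theorems 2 and 5 and Lemma 1 apply. If $p<1$, then $|\kappa|=(n-2)/2$ is bounded below. ∎

In our normalization, the function found by [Dolbeault and Toscani, 2014] is
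$$\varphi(t):=\frac d2\Big[\big(1+(p-1)\,t\big)^\lambda-1\Big]-\big(1+d\,(p-1)\big)\,t .$$

**Corollary 8.** *If $v$ is admissible and $\int|x|^2v\,dx=d$, then*
$$\mathcal J[v]\ge\varphi\big(\mathcal F[v]\big)+c\,\Delta[v].$$

*Proof.* The constraint gives $\mathsf P=1+(p-1)\mathcal F$. Hence $\mathcal J-\varphi(\mathcal F)=\frac d2\,\mathsf P^\lambda(\mathsf Q-1)$. Moreover $\mathsf P^\lambda\ge1$, because $\lambda(p-1)\ge0$. We conclude by Corollary 7. ∎

### 4.2. Limit cases: the logarithmic Sobolev and Saint-Venant inequalities

As $p\downarrow1$, $\mathfrak B$ tends to the standard Gaussian, and $\mathcal J$ tends to the deficit in the logarithmic Sobolev inequality. The limit of the integrand of $\mathcal F_\flat$ dominates $(\sqrt v-\sqrt{\mathfrak B})^2$. By Fatou's lemma, Theorem 5 thus gives a transport proof of the dimension-free estimate of [Dolbeault et al., 2025] for nonnegative functions.

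For the opposite limit, let $\Omega$ be an open set of finite measure and $\Omega^*$ a ball of the same measure. Let $T(\Omega):=\int\mathsf u\,dx$, where $\mathsf u\in\mathrm H^1_0(\Omega)$ solves $-\Delta\mathsf u=1$. The Fraenkel asymmetry is $\mathcal A(\Omega):=\inf_a|\Omega\,\triangle\,(a+\Omega^*)|/|\Omega|$.

**Corollary 9.** *There is a computable absolute constant $c>0$ such that, in every dimension,*
$$\frac{T(\Omega^*)}{T(\Omega)}\ge1+\frac cd\,\mathcal A(\Omega)^2 .$$

*Proof.* By scaling, we may assume that $\Omega^*$ has radius $\sqrt{d+2}$. Apply Corollary 7 to $v=\mathsf u^{2q}/\int\mathsf u^{2q}$ with $q<1$. With $\mathsf g:=\tau_+^{1/(1-q)}$,
$$\mathsf Q[v]=\frac{\int|\nabla\mathsf u|^2}{\int|\nabla\mathsf g|^2}\left(\frac{\int\mathsf g^{q+1}}{\int\mathsf u^{q+1}}\right)^{\lambda}\left(\frac{\int\mathsf u^{2q}}{\int\mathsf g^{2q}}\right)^{1+\frac{2(1+q)}{d(1-q)}}.$$
As $q\to0$, $\lambda\to2$ and $\mathsf g$ converges in $\mathrm H^1$ to a multiple of the torsion function of $\Omega^*$. Hence $\mathsf Q[v]\to T(\Omega^*)/T(\Omega)$. Meanwhile $v$ and $\mathfrak B$ converge in $\mathrm L^1$ to the uniform densities on $\Omega$ and $\Omega^*$.

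It remains to compare distances. The uniform density on any ball is at least as close in $\mathrm L^1$ to the uniform density on the concentric ball of measure $|\Omega|$ as it is to the one on $\Omega$. By the triangle inequality, the infimum over all balls is therefore at least $\mathcal A(\Omega)/2$. ∎

### 4.3. Optimality

**(i)** *The order $1/d$ in Corollary 7 is optimal for every $p$.* Take $w$ proportional to $g(\cdot-a)+g(\cdot+a)$ and let $|a|\to\infty$. Then $\mathsf Q-1\to2^{2/d}-1\le3/d$. Every profile misses one of the two bumps, so the $\mathrm L^1$ distance is at least $1-o(1)$. Two distant equal balls give the same conclusion for Corollary 9.

**(ii)** *The exponent is optimal.* For $d\ge2$ and $v=\mathfrak B(e^tx_1,e^{-t}x_2,x_3,\dots)$, we have $\mathcal J=2\sinh^2t$, and the $\mathrm L^1$ distance is of order $|t|$.

If $p>2$, the same family shows that the gradient term of Theorem 2 cannot appear in Theorem 5. The support of $v$ differs from every ball by a layer of thickness of order $|t|$. This layer contributes at least a multiple of $|t|^{(1+q)/(1-q)}\gg t^2$ to the squared gradient distance.

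**(iii)** *Trimming is necessary.* Fix $\sigma>1$. Add to $g_{0,\sigma}$ two symmetric smooth bumps of vanishing height, and renormalize the mass. Place the bumps so far away that the second moment equals $d$. Then $\mathsf Q\to1$, $\mathcal F\to t:=(\sigma^{d(p-1)}-1)/(p-1)$ and $\mathcal J\to\varphi(t)$. So $\varphi$ is optimal. Since $\varphi(t)=O(t^2)$, no inequality $\mathcal J\ge c\,\mathcal F$ holds, even for centred densities with second moment $d$.

**(iv)** *The dependence on $p_0$ cannot be removed if $d=2$.* In the units of Section 3.1, take $v=(1+\phi)\mathfrak B$, where $\phi$ is a fixed smooth, compactly supported function, odd in $x_1$ and in $x_2$, with $0<\sup|\phi|<1$. As $p\downarrow1/2$, both $\int\mathfrak B^p$ and $\int\mathfrak B^{2p-3}|\nabla\mathfrak B|^2$ diverge, while replacing $\mathfrak B$ by $v$ changes them by bounded amounts. Hence $\mathsf Q[v]\to1$, although $v$ stays away from the profiles.

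Some questions remain open. The constants can be computed from the proofs, but we have not tracked their numerical values, and they are certainly far from the best ones. We have not decided whether the dependence on $p_0$ is needed when $d=1$, nor whether the gradient term of Theorem 2 is controlled when $1<p\le2$.

## References

- Bianchi, G., and Egnell, H. (1991). A note on the Sobolev inequality. *J. Funct. Anal.* 100.
- Bobkov, S. G. (1999). Isoperimetric and analytic inequalities for log-concave probability measures. *Ann. Probab.* 27.
- Bobkov, S. G. (2003). Spectral gap and concentration for some spherically symmetric probability measures. *Lecture Notes in Math.* 1807.
- Bonforte, M., Dolbeault, J., Grillo, G., and Vázquez, J. L. (2010). Sharp rates of decay of solutions to the nonlinear fast diffusion equation via functional inequalities. *Proc. Natl. Acad. Sci. USA* 107.
- Bonforte, M., Dolbeault, J., Nazaret, B., and Simonov, N. (2025). Stability in Gagliardo-Nirenberg-Sobolev inequalities: flows, regularity and the entropy method. *Mem. Amer. Math. Soc.* 308.
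- Brasco, L., De Philippis, G., and Velichkov, B. (2015). Faber-Krahn inequalities in sharp quantitative form. *Duke Math. J.* 164.
- Caffarelli, L. A. (1996). Boundary regularity of maps with convex potentials II. *Ann. of Math.* 144.
- Carlen, E. A., and Figalli, A. (2013). Stability for a GNS inequality and the Log-HLS inequality, with application to the critical mass Keller-Segel equation. *Duke Math. J.* 162.
- Carrillo, J. A., and Vázquez, J. L. (2003). Fine asymptotics for fast diffusion equations. *Comm. Partial Differential Equations* 28.
- Cordero-Erausquin, D. (2017). Transport inequalities for log-concave measures, quantitative forms, and applications. *Canad. J. Math.* 69.
- Cordero-Erausquin, D., Nazaret, B., and Villani, C. (2004). A mass-transportation approach to sharp Sobolev and Gagliardo-Nirenberg inequalities. *Adv. Math.* 182.
- De Philippis, G., Mészáros, A. R., Santambrogio, F., and Velichkov, B. (2016). BV estimates in optimal transportation and applications. *Arch. Ration. Mech. Anal.* 219.
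- Del Pino, M., and Dolbeault, J. (2002). Best constants for Gagliardo-Nirenberg inequalities and applications to nonlinear diffusions. *J. Math. Pures Appl.* 81.
- Denzler, J., and McCann, R. J. (2005). Fast diffusion to self-similarity: complete spectrum, long-time asymptotics, and numerology. *Arch. Ration. Mech. Anal.* 175.
- Dolbeault, J., Esteban, M. J., Figalli, A., Frank, R. L., and Loss, M. (2025). Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence. *Camb. J. Math.* 13.
- Dolbeault, J., and Toscani, G. (2014). Stability results for logarithmic Sobolev and Gagliardo-Nirenberg inequalities. arXiv:1412.0475.
- Fathi, M., Indrei, E., and Ledoux, M. (2016). Quantitative logarithmic Sobolev inequalities and stability estimates. *Discrete Contin. Dyn. Syst.* 36.
- Figalli, A., Maggi, F., and Pratelli, A. (2010). A mass transportation approach to quantitative isoperimetric inequalities. *Invent. Math.* 182.
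- Guerra, A., Machado, J. M., and Ramos, J. P. G. (2026). On the effective sharp stability of the Faber-Krahn inequality. arXiv:2609.07772.
- Ledoux, M. (2004). Spectral gap, logarithmic Sobolev constant, and geometric bounds. *Surveys in Differential Geometry* IX.
- Milman, E. (2009). On the role of convexity in isoperimetry, spectral gap and concentration. *Invent. Math.* 177.
- Nguyen, V. H. (2017). The sharp Gagliardo-Nirenberg-Sobolev inequality in quantitative form. arXiv:1702.01039.
- Otto, F. (2001). The geometry of dissipative evolution equations: the porous medium equation. *Comm. Partial Differential Equations* 26.
- Seuffert, F. (2016). A stability result for a family of sharp Gagliardo-Nirenberg inequalities. arXiv:1610.06869.
- Urbas, J. (1997). On the second boundary value problem for equations of Monge-Ampère type. *J. Reine Angew. Math.* 487.
- Zhou, Y., and Zou, W. (2026). Gradient stability for the Sobolev inequality with optimal dimensional dependence. arXiv:2611.16946.
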